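\documentclass[a4paper,10pt]{amsart}
\usepackage[textheight=24cm,textwidth=16cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\bk}{\mathbf k}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ltag}{\mathcal L^{\mathrm{tag}}}
\newcommand{\Lcol}{\mathcal L^{\mathrm{col}}}
\newcommand{\Lcl}{\mathcal L^{\mathrm{cl}}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}

\title[The Lenard--Balescu limit]{On the Lenard--Balescu limit of the quantum mean field dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

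\begin{abstract}
We consider a gas of quantum particles with Boltzmann statistics, density $\rho$ and pair
interaction $V/\rho$, in dimension $d\ge2$. We follow it up to times of order $\rho$, when the
correlations neglected by the Hartree equation produce collisions. We prove that, as
$\rho\to\infty$, the equilibrium space--time correlations are governed by the linearized quantum
Lenard--Balescu equation, with its exact dielectric function, for arbitrarily large kinetic times.
A tagged particle obeys the corresponding linear equation and thermalizes. Letting then
$\hbar\to0$ gives the classical Lenard--Balescu diffusion. The dynamics is the full many-body
Schr\"odinger evolution, with no noise and no truncation. The potential is smooth, stable and of
zero integral, and its $L^1$ norm is below an absolute constant times the temperature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

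A mean field equation describes a large particle system only as long as correlations can be
ignored. For $N$ quantum particles with a bounded interaction, Paul, Pulvirenti and Simonella
\cite{PPS} showed that the $j$-marginal stays within $Ce^{Ct}j^2/N$ of a product of solutions of
the Hartree equation. This covers times of order $\log N$, and they point out that the dependence
on time is not optimal. Physics makes a precise prediction about what happens later. In a
homogeneous gas the Hartree dynamics is trivial, and the correlations of size $1/N$ act as
collisions. They become visible at times of order $N$, and they drive the gas to equilibrium
according to the equation of Lenard and Balescu \cite{Le,Ba60,Ba61}. In this equation each
collision is screened by all the other particles, through a dielectric function.

We study this prediction for an infinitely extended quantum gas at thermal equilibrium. The role of
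$N$ is played by the density $\rho$, that is, by the number of particles within the range of the
potential. We consider two situations.

\medskip\noindent
$\bullet$ {\it Collective fluctuations.} A fluctuation $M(p)\phi(\tau,x,p)$ of the phase space
density around the Maxwellian $M$, observed on space and time scales of order $\rho$, should solve
\[
\partial_\tau\phi+p\cdot\nabla_x\phi=\int\cB(p,q,k)M(q)
\big\{\phi(p+\hbar k)+\phi(q-\hbar k)-\phi(p)-\phi(q)\big\}\,dq\,dk .
\]
Here $\cB$ is the golden rule rate for the screened potential $\hat V(k)/\varepsilon(k,\omega)$;
see \eqref{kernel}.

\smallskip\noindent
$\bullet$ {\it Tagged particle.} The distribution $M\phi$ of one marked particle should solve
\[
\partial_\tau\phi+p\cdot\nabla_x\phi=\int\cB(p,q,k)M(q)\big\{\phi(p+\hbar k)-\phi(p)\big\}\,dq\,dk .
\]

\medskip
Do these irreversible equations follow from the Hamiltonian dynamics? To our knowledge no
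Lenard--Balescu equation, classical or quantum, linear or nonlinear, has been derived from it on its
own time scale. The known results stop long before the first collision, at times
$(\log N)^{1-\delta}$ for quantum particles \cite{LB} and at a small power of $N$ for classical
particles near equilibrium \cite{DSR}, or they concern simplified systems without screening
\cite{DLB,BLB}. Section \ref{literature} gives details.

A power counting indicates why the quantum problem can be solved. A term of the Duhamel series is
described by a graph, with $m$ vertices for the particles and $n$ edges for the interactions. Its
prefactor is $\rho^{m-1-n}=\rho^{-\ell}$, where $\ell$ is the number of independent cycles.
Averaging over the momentum of a particle confines one interaction time to an interval of length
$O(1)$. This disposes of the edges of a spanning tree and leaves $\ell$ free times. Each term is
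therefore $O((t/\rho)^\ell)$, which is bounded on the kinetic scale. If two cycles share an edge,
one more time is confined. So only the graphs made of edge-disjoint rings survive, and the sum over
the length of a ring is the geometric series for $|\varepsilon|^{-2}$.

In this paper we turn this argument into a proof of both equations, for all kinetic times
(Theorem \ref{main}). The number of graphs grows factorially, so we stop the expansion at a finite
order and must control the remainder, which contains the full dynamics. The main tool is
Proposition \ref{onestep}. It says that over a short kinetic time the evolution of any Duhamel term
is approximated, in the variance norm of the Gibbs state, by finitely many new Duhamel terms, with
an error that is geometrically small uniformly in $\rho$. This norm is conserved, so the statement
can be iterated.

Several ingredients come from earlier work. The control of a remainder on short time windows is due
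to Erd\H os and Yau \cite{EY}, and Lukkarinen and Spohn \cite{LS11} combined it with stationarity.
Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} reached long times for hard spheres by
pruning the expansion after each step with the invariant measure. The formal summation of rings goes
back to Balescu. What we add is a bound on all the graphs of the mean field scaling, up to order
$\log\rho$, that is strong enough for this scheme. Rings of every length contribute to the limit,
and shortening the time step does not make the long ones small. We control them by a commutator
gain at all but $O(\ell)$ edges, which also makes our assumption on $V$ independent of $\hbar$.

Section \ref{modmain} contains the model, the main result and the diagrammatic expansion. The
theorem is proved in Section \ref{proofmain}. Section \ref{applications} treats the classical limit
and compares our results with the literature. The rings are summed in the Appendix.

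We end with a word on Newtonian particles. In our graphs each edge carries a factor
$\frac2\hbar\sin(\frac\hbar2k\cdot\eta)$, where $\eta$ may be as large as $t$. At $\hbar=0$ this
factor grows with time and the power counting fails. We obtain the classical Lenard--Balescu
diffusion by letting $\hbar\to0$ after $\rho\to\infty$, and we prove nothing about the opposite
order.

\section{Model and main result}\label{modmain}

\subsection{The model}

We use units in which the mass and the temperature are $1$. The letter $C$ denotes constants that
may depend on $d$, $V$ and $\hbar$. Absolute constants are identified as such.

\subsubsection{State of the gas}
Let $d\ge2$, $\hbar>0$, $\Lambda=(\R/L\Z)^d$ and $\Lambda^*=\frac{2\pi}L\Z^d$. The potential
$V\not\equiv0$ is a real even Schwartz function on $\R^d$, and $\hat V(k)=\int e^{-ik\cdot x}V(x)dx$.
We assume throughout that, for some $B_0$ and all $N$, $x_1,\dots,x_N$,
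\begin{equation}\label{hyp}
\sum_{1\le i<j\le N}V(x_i-x_j)\ge-B_0N,\qquad \hat V(0)=0,
\end{equation}
and we set $\gamma=\|V\|_{L^1}$. The first condition is stability, and it holds if $\hat V\ge0$.
The second gives $|\hat V(k)|\le C_A|k|^2(1+|k|)^{-A}$ for every $A$.

On $L^2(\Lambda^N)$, with $p_j=-i\hbar\nabla_{x_j}$ and $V_L$ the periodization of $V$, let
\[
H=H_0+U,\qquad H_0=\frac12\sum_j|p_j|^2,\qquad
U=\frac1\rho\sum_{i<j}V_L(x_i-x_j)=\frac1{\rho|\Lambda|}\sum_{i<j}\sum_{k\in\Lambda^*}
\hat V(k)e^{ik\cdot(x_i-x_j)} .
\]
An observable is a sequence $X=(X_N)$ of bounded operators whose norms grow at most polynomially in
$N$. It evolves by $\alpha_tX=e^{itH/\hbar}Xe^{-itH/\hbar}$, and $\alpha^0_t$ denotes the free
evolution. The grand canonical Gibbs state is
\[
\E[X]=\frac1Z\sum_{N\ge0}\frac{z^N}{N!}\Tr\big(e^{-H}X_N\big),\qquad z=(2\pi\hbar^2)^{d/2}\rho .
\]
The trace is over all of $L^2(\Lambda^N)$. Thus the statistics is that of Boltzmann, as for the
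factorized mixed states of \cite{PPS,LB}.

We shall use the Weyl operators $W(K,\eta)=e^{i(K\cdot x+\eta\cdot p)}$, for one or several
particles. The product of two of them is $W(K+K',\eta+\eta')$ times the phase
$e^{-i\hbar(K\cdot\eta'-\eta\cdot K')/2}$. Moreover $\alpha_t^0W(K,\eta)=W(K,\eta+tK)$ and
\begin{equation}\label{weyl}
\frac i\hbar\big[W(k,tk),W(K,\eta)\big]
=\frac2\hbar\sin\Big(\frac\hbar2\,k\cdot(\eta-tK)\Big)\,W(K+k,\eta+tk).
\end{equation}

\subsubsection{Static correlations}
The next lemma contains all we need about the Gibbs state. It follows from the Mayer expansion for
Brownian paths \cite{Gi,PU}.

\begin{Lem}\label{static}
Let $\gamma\le1/30$ and let $\rho,L$ be large. There are functions $g_r^L$, $r\ge1$, each bounded
uniformly in $\rho$ and $L$, such that
\begin{equation}\label{cluster}
\E\Big[\sum_{i_1,\dots,i_m\ \mathrm{distinct}}\ \prod_{j=1}^mW_{i_j}(K_j,\eta_j)\Big]
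=\sum_\pi\prod_{B\in\pi}\rho|\Lambda|\,\mathbf 1\Big\{\sum_{j\in B}K_j=0\Big\}\,
g^L_{|B|}(K_B,\eta_B),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,m\}$. As $L\to\infty$, $g_r^L$ converges locally
uniformly to a continuous function $g_r$, and
\begin{equation}\label{gbound}
|g_r(K,\eta)|\le22\,r!\,e^{-|\eta|^2/2}.
\end{equation}
As $\rho\to\infty$, for fixed $\xi\in\R^d$ and locally uniformly in $\eta$,
\begin{equation}\label{glimit}
g_1(0,\eta)\to e^{-|\eta|^2/2},\qquad g_2\big((\xi/\rho,-\xi/\rho),\eta\big)\to0 .
\end{equation}
\end{Lem}

\begin{proof}
By the Feynman--Kac formula, a particle carrying $W(K_j,\eta_j)$ is represented by a path
\[
\mathsf x_j(u)=x_j+(u-\tfrac12)\hbar\eta_j+u\zeta_j+\hbar\,\mathsf b_j(u),\qquad0\le u\le1,
\]
with weight $\rho\,e^{iK_j\cdot x_j}e^{-|\eta_j+\zeta_j/\hbar|^2/2}dx_j$. Here $\mathsf b_j$ is a
standard Brownian bridge and $\zeta_j\in L\Z^d$. The other particles have $K_j=\eta_j=0$. The paths
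interact through $U_{ij}=\rho^{-1}\int_0^1V_L(\mathsf x_i-\mathsf x_j)du$. The Mayer expansion gives
\eqref{cluster} with
\begin{equation}\label{mayer}
g_r^L=\sum_{N\ge r}\frac{\rho^{N-1}}{(N-r)!}\sum_{\zeta}\prod_{j=1}^Ne^{-|\eta_j+\zeta_j/\hbar|^2/2}\;
\mathbb E_{\mathsf b}\int_{\Lambda^{N-1}}e^{iK\cdot x}\,\mathcal U_N\,dx_2\cdots dx_N\Big|_{x_1=0},
\end{equation}
provided the series converges absolutely. The Ursell function $\mathcal U_N$ is given by the tree
formula \cite{BK,AR}
\[
\mathcal U_N=\sum_{\mathcal T}\prod_{ij\in\mathcal T}(-U_{ij})\int_{[0,1]^{\mathcal T}}
\exp\Big(-\sum_{i<j}v_{ij}^{\mathcal T}U_{ij}\Big)dv ,
\]
where $\mathcal T$ runs over the $N^{N-2}$ trees on $\{1,\dots,N\}$ and $v^{\mathcal T}_{ij}$ is the
minimum of $v$ on the path from $i$ to $j$.

Applying \eqref{hyp} to periodic configurations shows that $V_L$ is stable, uniformly in $L\ge1$.
The matrix $v^{\mathcal T}$ is an average of indicator matrices of partitions. Hence the exponential
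is at most $e^{CN/\rho}\le2^N$, and integrating along the tree gives
$\rho^{N-1}\int|\mathcal U_N|\le2^NN^{N-2}\gamma^{N-1}$, whatever the shapes of the paths. Each sum
over $\zeta_j$ is at most $2$. So \eqref{mayer} converges uniformly, and we can let $L\to\infty$ in
each term. Only $\zeta=0$ survives. With $y=2e\gamma\le\frac12$, the bound \eqref{gbound} follows from
\[
2e\sum_{N\ge r}\frac{N!}{(N-r)!}\,y^{N-1}=2e\,r!\,\frac{y^{r-1}}{(1-y)^{r+1}}\le8e\,r! .
\]
Finally let $\rho\to\infty$ and $K\to0$. In a term with $N\ge2$ the exponential and the phase tend
to $1$, and the integral along a tree tends to $(-\int V)^{N-1}=0$. This proves \eqref{glimit}.
\end{proof}

\subsubsection{Fluctuation fields}
A {\it test function} is a function $\varphi(p)=\int e^{i\eta\cdot p}\mu(d\eta)$, where $\mu$ is a
finite complex measure. Schwartz functions and constants are examples. Fix $\xi\in\R^d$ and let
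$\xi_L$ be a point of $\Lambda^*$ nearest to $\xi/\rho$. We set
\[
\Phi(\varphi)=\sum_jc_j\int W_j(\xi_L,\eta)\,\mu(d\eta).
\]
This is the sum over the particles of the Weyl quantization of $c_je^{i\xi_L\cdot x}\varphi(p)$. In
the {\it collective case} $c_j=1$. In the {\it tagged case} the $c_j$ are independent symmetric
signs, constant in time, and $\E$ includes the average over them. We define
\[
(X,Y)=\frac{\E[X^*Y]-\E[X^*]\,\E[Y]}{\rho|\Lambda|},\qquad\|X\|^2=(X,X).
\]
This form is nonnegative, and $\|\alpha_tX\|=\|X\|$. In the tagged case
$(\Phi(\psi),\alpha_t\Phi(\varphi))$ is the correlation of a particle at time $0$ with the same
particle at time $t$.

\subsubsection{Kinetic equations}
Let $M(p)=(2\pi)^{-d/2}e^{-|p|^2/2}$ and $\langle\psi,\varphi\rangle_M=\int\bar\psi\varphi M$. The
dielectric function is $\varepsilon=1+\chi$, where
\begin{equation}\label{chi}
\chi(k,\omega)=\hat V(k)\int_0^\infty e^{-it\omega}\,\frac2\hbar\sin\Big(\frac{\hbar t|k|^2}2\Big)
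e^{-t^2|k|^2/2}\,dt .
\end{equation}
Note that $|\chi|\le|\hat V(k)|\le\gamma$. With $p'=p+\hbar k$ and $q'=q-\hbar k$, we set
\begin{equation}\label{kernel}
\cB(p,q,k)=\frac1{(2\pi)^{d-1}\hbar^2}\,
\frac{\hat V(k)^2\;\delta\big(k\cdot(p-q+\hbar k)\big)}{|\varepsilon(k,k\cdot p+\hbar|k|^2/2)|^2},
\end{equation}
\begin{align*}
\Lcol\phi(p)&=\int\cB\,M(q)\{\phi(p')+\phi(q')-\phi(p)-\phi(q)\}\,dq\,dk,\\
\Ltag\phi(p)&=\int\cB\,M(q)\{\phi(p')-\phi(p)\}\,dq\,dk .
\end{align*}
We write $\cL$ for $\Lcol$ or $\Ltag$ according to the case. The measure
$\cB M(p)M(q)\,dp\,dq\,dk$ is invariant under $(p,q,k)\mapsto(p',q',-k)$ and under
$(p,q,k)\mapsto(q,p,-k)$. Moreover $\int\cB M(q)\,dq\,dk\le C\int\hat V^2|k|^{-1}dk<\infty$. Hence
$\cL$ is bounded, self-adjoint and nonpositive on $L^2(M)$.

\subsection{Main result}

\begin{Thm}\label{main}
There is an absolute constant $\gamma_0>0$ with the following property. Let $d\ge2$ and $\hbar>0$,
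and let $V$ satisfy \eqref{hyp} and $\|V\|_{L^1}\le\gamma_0$. Then, in the collective and in the
tagged case, for all $\tau\ge0$, $\xi\in\R^d$ and all test functions $\varphi,\psi$,
\begin{equation}\label{eqmain}
\lim_{\rho\to\infty}\ \limsup_{L\to\infty}\
\Big|\big(\Phi(\psi),\alpha_{\rho\tau}\Phi(\varphi)\big)
-\big\langle\psi,e^{\tau(i\xi\cdot p+\cL)}\varphi\big\rangle_M\Big|=0 .
\end{equation}
\end{Thm}

The theorem also solves an initial value problem. Let $\psi$ be a test function with
$\int|\psi|^2M=1$. Mark one particle, say the first, and take it out of equilibrium by replacing
$e^{-H}$ with $\psi(p_1)e^{-H}\psi(p_1)^*$. Its momentum distribution at time $t$ is the probability
measure $f_t^{\rho,L}$ given by
\[
\int\varphi\,df_t^{\rho,L}=
\frac{\E\big[\sum_j\psi(p_j)^*\,\alpha_t(\varphi(p_j))\,\psi(p_j)\big]}{\E\big[\sum_j|\psi(p_j)|^2\big]} .
\]

\begin{Cor}\label{thermal}
Under the assumptions of Theorem \ref{main}, let $f_\tau=Me^{\tau\Ltag}|\psi|^2$. For all
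$\tau\ge0$ and all test functions $\varphi$,
\[
\lim_{\rho\to\infty}\limsup_{L\to\infty}\Big|\int\varphi\,df^{\rho,L}_{\rho\tau}-\int\varphi f_\tau\Big|=0 .
\]
Moreover $f_\tau\to M$ in $L^1$ as $\tau\to\infty$.
\end{Cor}

\begin{proof}
Let $\varrho_N=e^{-H}/\Tr e^{-H}$ on $L^2(\Lambda^N)$ and $T=e^{i\eta\cdot p_1}$. Pinsker's
inequality for $\varrho_N$ and $T\varrho_NT^*$ gives
\[
\big(\Tr|[T,\varrho_N]|\big)^2\le2\Tr\varrho_N(TUT^*-U).
\]
Multiply by $N/(\rho|\Lambda|)$ and average over $N$. By \eqref{cluster} the right side becomes
\[
\frac2{\rho|\Lambda|}\sum_k\hat V(k)(e^{i\hbar k\cdot\eta}-1)\,g_2^L\big((k,-k),0\big)=O(1/\rho),
\]
uniformly in $\eta$ and $L$. So we may commute $\psi(p_j)$ with the Gibbs operator. The numerator of
$\int\varphi\,df_t^{\rho,L}$, divided by $\rho|\Lambda|$, is then
$(\Phi(|\psi|^2),\alpha_t\Phi(\varphi))+O(\rho^{-1/2})$, in the tagged case with $\xi=0$. The
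denominator, divided by $\rho|\Lambda|$, tends to $1$ by \eqref{glimit}. Now apply Theorem \ref{main}.

If $\Ltag\phi=0$, then $\phi(\cdot+\hbar k)=\phi$ for almost all $k$ in the open set
$\{\hat V\ne0\}$, so $\phi$ is constant. The last statement follows from the spectral theorem.
\end{proof}

\begin{Rmk}
At inverse temperature $\beta$ the smallness condition reads $\beta\|V\|_{L^1}\le\gamma_0$. Up to
the value of the constant, this is the convergence condition for the Mayer series. It does not
involve $\tau$ or $\hbar$. The potential is fixed as $\rho\to\infty$, so the screening is retained
to all orders.
\end{Rmk}

\begin{Rmk}\label{neutral}
The condition $\hat V(0)=0$ also appears in work on the weak coupling limit \cite{CG,CH}. Here it is
an infrared cutoff, and it can be placed at an arbitrarily large length. Indeed, let $V_0$ be a real
even Schwartz function with $\hat V_0\ge0$ and $\|V_0\|_{L^1}\le\gamma_0/2$. The theorem applies to
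$\hat V=(1-e^{-R^2|k|^2})\hat V_0$ for every $R>0$. As $R\to\infty$, the operator $\cL$ converges in
norm to that of $V_0$. We do not prove that this limit commutes with $\rho\to\infty$.
\end{Rmk}

\subsection{The Duhamel expansion}\label{duhamel}

Let $\cV=\frac i\hbar[U,\,\cdot\,]$, $S_0(t)=\alpha_t^0$ and
$S_{n+1}(t)=\int_0^t\alpha^0_{t-u}\cV S_n(u)\,du$. Then
\begin{equation}\label{duh}
\alpha_t=\sum_{j\le n}S_j(t)+\int_0^t\alpha_{t-u}\cV S_n(u)\,du,\qquad
S_n(t+u)=\sum_{i+j=n}S_j(u)S_i(t).
\end{equation}

\begin{Def}
A {\it word} is an observable $X=S_{n_h}(u_h)\cdots S_{n_1}(u_1)\Phi(\varphi)$, where $h\ge0$ and
$\varphi$ is an exponential $e^{i\eta\cdot p}$. It is a {\it $\theta$-word} if
$u_1=\dots=u_h=\theta\rho$.
\end{Def}

With $t=\sum u_i$, $n=\sum n_i$ and $U(t)=\alpha^0_tU$, a word is the integral of
\[
\tfrac i\hbar\big[U(t_n),\dots\tfrac i\hbar[U(t_1),\alpha_t^0\Phi(\varphi)]\dots\big]
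\]
over $t>t_1>\dots>t_n>0$. The first $n_1$ times lie in the top interval of length $u_1$, the next
$n_2$ in the following interval, and so on. A final application of $\cV$ adds one commutator with
time fixed at $0$. We call that commutator {\it frozen}.

Let $X,Y$ be words, each possibly followed by $\cV$. Since $X^*$ is the same expression built on
$\Phi(\varphi)^*$, formula \eqref{weyl} writes $X^*Y$ as a superposition of Weyl operators. We group
the terms according to which particle labels coincide, and apply \eqref{cluster}. The result is a
sum over {\it diagrams}. A diagram consists of:
\begin{itemize}
\item particles $1,\dots,m$, and a {\it root} for each of the two copies $X^*$ and $Y$ (in the
tagged case the two roots coincide);
\item for each copy, a sequence of {\it edges} (pairs of distinct particles), one for each
commutator, each of which meets the root or an earlier edge of that copy;
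\item a partition $\pi$ of the particles.
\end{itemize}
Every particle is a root or lies on an edge. Subtracting $\E[X^*]\E[Y]$ leaves exactly the diagrams
in which the edges and the blocks of $\pi$ connect all the particles.

Let $G$ be the multigraph on $\{1,\dots,m\}$ formed by the edges that are not frozen. From now on
$n$ is their number, $c$ is the number of components of $G$, and $f\le2$ is the number of frozen
edges. Then $c\le2+f$ and $m\le n+4$. We set
\[
\ell=n-m+c,\qquad s=m-|\pi|,\qquad\ell'=f+s-c+1\ge(s-1)_+ .
\]
An edge $a$ has a time $t_a$ and a momentum $k_a$. Let $\bk_a\in(\R^d)^m$ have the entries $k_a$ and
$-k_a$ at its two endpoints, and $0$ elsewhere. The final Weyl operator has the arguments
\[
K=K^0+\sum_a\bk_a,\qquad\eta=\eta^0+\sum_at_a\bk_a .
\]
Here $K^0$ and $\eta^0$ are supported on the roots, and the roots contribute $-\xi_L$ and $\xi_L$
to $K^0$.

The constraints in \eqref{cluster} are Kirchhoff's law on an enlarged graph. It contains all the
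edges and, for each block $B$, a star of $|B|-1$ links carrying the momenta $K_j$. This graph is
connected and has $\ell+\ell'$ independent cycles. The momenta outside any spanning tree are free
and determine the others. Each edge has a factor $(\rho|\Lambda|)^{-1}$ and each block a factor
$\rho|\Lambda|$. With the normalization of $(X,Y)$, the total is $(\rho|\Lambda|)^{-\ell-\ell'}$.
The sums over free momenta are thus Riemann sums, and Lemma \ref{static} gives
\begin{equation}\label{diagrams}
\lim_{L\to\infty}(X,Y)=\sum_{\rm diagrams}\frac{\rho^{-\ell-\ell'}}{m!}\int dt\int
\frac{dk}{(2\pi)^{d(\ell+\ell')}}\;\mathcal A,\qquad
\mathcal A=\prod_a\hat V(k_a)\Gamma_a\prod_{B\in\pi}g_{|B|}(K_B,\eta_B),
\end{equation}
where $\xi_L$ has become $\xi/\rho$. The factor $\Gamma_a$ is the sine factor in \eqref{weyl}, with
$k=\bk_a$, $t=t_a$, and the arguments reached in the copy of $a$ just before this edge. In
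particular $|\Gamma_a|\le2/\hbar$.

We now describe the limit of a fixed word. For $r\ge2$, define $\cL_r$ like $\cL$, with
$|\varepsilon|^{-2}$ replaced by
\begin{equation}\label{er}
e_r(\chi)=\sum_{i+j=r-2}(-\chi)^i(-\bar\chi)^j .
\end{equation}
Its norm on $L^2(M)$ is at most $Cr\gamma^{r-2}$, and $\cL=\sum_r\cL_r$. Given $\theta>0$, let $P_n$
be the coefficient of $\lambda^n$ in $\exp\theta(i\xi\cdot p+\sum_r\lambda^r\cL_r)$. The Dyson series
shows that
\begin{equation}\label{sumP}
\sum_{n\ge0}P_n=e^{\theta(i\xi\cdot p+\cL)}\qquad\text{in operator norm.}
\end{equation}
The proof of the next statement is given in the Appendix.

\begin{Prop}\label{termwise}
Let $\gamma\le1/30$. For exponentials $\varphi,\psi$ and fixed $\theta,n_1,\dots,n_h$,
\[
\lim_{\rho\to\infty}\lim_{L\to\infty}\big(\Phi(\psi),S_{n_h}(\theta\rho)\cdots S_{n_1}(\theta\rho)\Phi(\varphi)\big)
=\langle\psi,P_{n_h}\cdots P_{n_1}\varphi\rangle_M .
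\]
\end{Prop}

\section{Proof of Theorem \ref{main}}\label{proofmain}

The theorem will follow by iterating an estimate for one time step. In it, a $\theta$-word $X$ is
fixed in the sense that $\xi,\varphi,h,n_1,\dots,n_h$ do not depend on $\rho$ and $L$.

\begin{Prop}\label{onestep}
There is an absolute constant $\gamma_0>0$ such that, if $\gamma\le\gamma_0$, the following holds
for some $\theta_0=\theta_0(d,V,\hbar)>0$. For every $\theta\le\theta_0$ and every $\theta$-word $X$
there is a constant $C_X$ such that, for all $\bar n\ge0$,
\[
\limsup_{\rho\to\infty}\ \limsup_{L\to\infty}\
\Big\|\alpha_{\theta\rho}X-\sum_{i\le\bar n}S_i(\theta\rho)X\Big\|\le C_X\,2^{-\bar n}.
\]
\end{Prop}

It is essential that $\theta_0$ does not depend on $X$. We prepare the proof with three lemmas,
which bound the integrand of a diagram, its integral, and the number of diagrams. We set
$w(k)=(1+|k|)^{-d-2}$ and assume $\gamma\le1/30$ and $\rho\ge|\xi|$.

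\begin{Lem}\label{pointwise}
For every diagram and every set $E$ of at most $\ell+1$ edges of $G$,
\begin{equation}\label{eqpoint}
|\mathcal A|\le22^m(Cm)^s\,C^{\ell+1}\gamma^n\prod_{j=1}^mw(K_j)\prod_{a\ \rm frozen}w(k_a)\;
\prod_{a\in E}w(k_a)\prod_{a\in G}|k_a|\;e^{-|\eta|^2/4}.
\end{equation}
\end{Lem}

\begin{proof}
Call a particle {\it special} if it is a root, an endpoint of a frozen edge, or a member of a block
of size at least $2$. There are at most $2s+6$ special particles. Every other particle has $K_j=0$.
If one of these has degree $1$ in $G$, its edge has zero momentum and $\mathcal A=0$. So we may
assume that they all have degree at least $2$. Since $\sum_j(\deg j-2)=2\ell-2c$, only
$O(\ell+s+1)$ edges meet a particle that is special or has degree at least $3$.

An edge of $G$ either introduces a particle that is new in its copy, or joins two old ones. The
edges of the first kind form one tree in each copy. Hence there are at most $\ell$ edges of the
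second kind, and at most $\ell+1$ particles belong to both trees. Call an edge {\it regular} if it
is of the first kind, is not in $E$, and has two endpoints that are not special, have degree $2$
and belong to one tree only. We have shown that all but $O(\ell+s+1)$ edges are regular.

Let $a$ be regular, and let $i$ be its old endpoint. Then $a$ is the last edge acting on $i$, and it
does not change $\eta_i-t_aK_i$. The final value of this quantity is $\eta_i$, because $K_i=0$. The
arguments of the new endpoint vanish before $a$. Therefore
\[
|\hat V(k_a)\Gamma_a|\le\gamma\,|k_a|\,|\eta_i| .
\]
Distinct regular edges have distinct old endpoints. We absorb each $|\eta_i|$ in the Gaussian of
\eqref{gbound}, using $|\eta_i|e^{-|\eta_i|^2/4}\le1$.

For the other edges of $G$ we use $|\hat V(k_a)\Gamma_a|\le C\gamma|k_a|w(k_a)^3$, and for the
frozen edges $|\hat V(k_a)\Gamma_a|\le Cw(k_a)^3$. A special particle meets no regular edge, and
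$1+|K_j|\le2\prod_{a\ni j}(1+|k_a|)$. So two of the three powers of $w$ produce
$C^{s+1}\prod_jw(K_j)$. Finally $\prod_B|B|!\le m^s$.
\end{proof}

Let $G$ be any multigraph without self-edges, with $m$ vertices, $n$ edges and $\ell$ independent
cycles. Given intervals $I_a$, we define
\[
\cI(G)=\sup_{K',\eta^0}\int_{\sum_a\bk_a=K'}dk\int_{\prod_aI_a}dt\;
\Big(\min_{|E|\le\ell+1}\prod_{a\in E}w(k_a)\Big)\prod_a|k_a|\;
\exp\Big(-\frac14\Big|\eta^0+\sum_at_a\bk_a\Big|^2\Big).
\]
A {\it spanning forest} consists of a spanning tree of each component, and the remaining $\ell$ edges
are its {\it chords}. The measure $dk$ is Lebesgue measure in the momenta of the chords, and it does
not depend on the forest. We call $G$ a {\it cactus} if each edge lies on at most one cycle.

\begin{Lem}\label{graph}
For every spanning forest $F$,
\[
\cI(G)\le6^nC^\ell\prod_{b\notin F}|I_b| .
\]
If $G$ is not a cactus, the bound holds with an additional factor $Cm^{1/4}(\min_a|I_a|)^{-1/2}$.
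\end{Lem}

\begin{proof}
Write $\eta=\eta^0+\sum_at_a\bk_a$, and choose a base vertex in each tree of $F$. Associate to an
edge $e\in F$ its endpoint $j(e)$ farther from the base. The time $t_e$ occurs only in $\eta_{j(e)}$
and in the entry of the parent of $j(e)$. Integrating first the edges nearest to the base, we get
\begin{equation}\label{treeint}
\int\prod_{e\in F}|k_e|\,e^{-|\eta_{j(e)}|^2/8}\,dt_e\le(8\pi)^{|F|/2}\le6^n ,
\end{equation}
whatever the times of the chords. Take for $E$ the set of chords. Each chord then gives
$|I_b|\int|k|w(k)dk$. This proves the first bound, and a factor $e^{-|\eta|^2/8}$ has not been used.

Suppose that $G$ is not a cactus. Then the fundamental cycles are not edge-disjoint, so some
$e\in F$ lies on the cycles of two chords $b\ne b'$. Add $e$ to $E$. Removing $e$ cuts its tree in
two. Let $y$ be the sum of $\eta_j$ over one of the two parts, so that $|\eta|^2\ge|y|^2/m$. The only
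time of $F$ on which $y$ depends is $t_e$, through the term $\pm t_ek_e$. Denote by $\perp$ the
projection orthogonal to $k_e$. Then $y^\perp$ does not depend on the times of $F$, and
$\partial y^\perp/\partial t_b=\pm k_b^\perp$. After using \eqref{treeint}, we integrate in $t_b$:
\[
\int_{I_b}e^{-|y^\perp|^2/8m}dt_b\le\min\Big(|I_b|,\frac{\sqrt{8\pi m}}{|k_b^\perp|}\Big)
\le|I_b|\,\frac{(8\pi m)^{1/4}}{|I_b|^{1/2}\,|k_b^\perp|^{1/2}} .
\]
For the momentum integral we use the forest $(F\setminus\{e\})\cup\{b'\}$, in which $k_e$ and $k_b$
are both free. We have $|k_{b'}|w(k_{b'})\le1$. Since $d\ge2$, the integral
$\int|k_b|w(k_b)|k_b^\perp|^{-1/2}dk_b$ is bounded uniformly in $k_e$.
\end{proof}

\begin{Lem}\label{count}
Consider the sequences of $n$ edges on $\{1,\dots,m\}$. At most
$m!\,n!\,e^{m+1}m^{2\ell}/\ell!$ of them form a graph with $\ell$ independent cycles. At most
$m!\,n!\,e^{m+1}3^m$ of them form a cactus.
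\end{Lem}

\begin{proof}
There are at most $(m+1)^{m-1}\le e^{m+1}m!$ forests. The edges of a spanning forest can be placed
in the sequence in $n!/\ell!$ ways, and each chord can be chosen in at most $m^2$ ways. This gives
the first bound.

For a cactus, take a depth-first spanning forest, started at the smallest vertex of each component.
Each cycle consists of a descending path and of the chord joining its ends, and these paths are
edge-disjoint. Mark each edge of the forest as lying on no cycle, as the top edge of such a path, or
as a later edge of one. The marks determine the chords. Finally, the edges can be ordered in at most
$n!$ ways.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onestep}]
We expand to order $N_1$ on the whole step, and continue to order $N_2$ on windows of length
$\delta$, where
\[
N_1=\lceil\sqrt{\log\rho}\,\rceil,\qquad N_2=\lceil2\log\rho\rceil,\qquad
\kappa=\lceil\log\rho\rceil^3,\qquad\delta=\theta\rho/\kappa .
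\]
Let $Y=S_j(u)S_i(t)X$, with $i\le N_1$, $j\le N_2$, $t\le\theta\rho$ and $u\le\delta$. We claim
that, for $\rho$ large and uniformly in these parameters,
\begin{equation}\label{key}
\lim_{L\to\infty}\big(\|Y\|+\|\cV Y\|\big)\le C_X\,2^{-i-j}.
\end{equation}

We apply \eqref{diagrams} to $\|Y\|^2$ and to $\|\cV Y\|^2$. Let $n_X$ be the number of commutators
in $X$. Then $n=2(n_X+i+j)$, so $m\le5\log\rho$. The number of edges of $G$ that do not come from
$S_j(u)$ is $n_*=2(n_X+i)\le3\sqrt{\log\rho}$.

Insert \eqref{eqpoint}, minimized over $E$, and extend the sum to all sequences of edges giving a
connected diagram. The majorant is invariant under permutations of the edges of $G$. We may
therefore drop the ordering of the times inside each factor $S$ of each copy, and divide by the
factorial of its order. The product of these factorials is at least
\[
(i!\,j!)^2\ge\frac{n!}{5^n(2n_X)!}.
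\]
Next we enlarge the time intervals, to length $\delta$ for the edges of $S_j(u)$ and to length
$\theta\rho$ for the others. Note that $\delta\ge\sqrt\rho$.

For fixed $K$ and fixed frozen momenta, the integral over the times and the remaining momenta is at
most $\cI(G)$. At least $\ell-n_*$ chords have an interval of length $\delta$. So Lemma \ref{graph}
gives
\[
C^\ell\rho^{-\ell}\,\cI(G)\le6^n(C'\theta)^\ell\times
\begin{cases}1&\text{if $G$ is a cactus,}\\ \rho^{-1/5}\kappa^{\,n_*-\ell}&\text{otherwise,}\end{cases}
\]
where $C'$ depends only on $d,V,\hbar$. We set $\theta_0=1/C'$.

The other $\ell'$ free momenta can be chosen among the $K_j$ and the frozen momenta. They are
integrated against the weights $w$ in \eqref{eqpoint}, which gives $C^{s+1}$. There are at most
$m^6$ choices of roots and frozen edges, and at most $m^{2s}$ partitions with a given $s$. Together
these contribute
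\[
Cm^6\sum_{s\ge0}(Cm^3)^s\rho^{-(s-1)_+}\le Cm^9 .
\]
Summing over $G$ with Lemma \ref{count}, we bound the limits of $\|Y\|^2$ and $\|\cV Y\|^2$ by
\[
C_X(30\gamma)^n\sum_{m\le n+4}(22e)^mm^9\Big(3^m+\rho^{-1/5}\kappa^{n_*}e^{m^2/\kappa}\Big).
\]
Now $m^2/\kappa\to0$ and $\kappa^{n_*}=\rho^{o(1)}$. So this is at most $C_X(C_0\gamma)^n$, with an
absolute constant $C_0\geq15$. We take $\gamma_0=1/(2C_0)$, and \eqref{key} follows.

Let $\Sigma(t)=\sum_{i<N_1}S_i(t)$. Since $\Sigma(0)$ is the identity,
\[
\alpha_{\theta\rho}-\Sigma(\theta\rho)=\sum_{l=0}^{\kappa-1}\alpha_{(\kappa-1-l)\delta}
\big\{\alpha_\delta\Sigma(l\delta)-\Sigma(l\delta+\delta)\big\}.
\]
By the two identities \eqref{duh}, the expression in braces equals
\[
\sum_{i<N_1}\Big(\sum_{j=N_1-i}^{N_2}S_j(\delta)+\int_0^\delta\alpha_{\delta-u}\cV S_{N_2}(u)\,du\Big)
S_i(l\delta).
\]
The full dynamics occurs only on the left, and it preserves the norm. For fixed $\rho$ the norms
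under the integral are bounded uniformly in $u$ and $L$. Hence \eqref{key} gives
\[
\limsup_{L\to\infty}\big\|\alpha_{\theta\rho}X-\Sigma(\theta\rho)X\big\|
\le2C_X\big(\kappa N_12^{-N_1}+\theta\rho\,2^{-N_2}\big),
\]
which tends to $0$ as $\rho\to\infty$. The terms $\bar n<i<N_1$ of $\Sigma(\theta\rho)X$ are bounded
by \eqref{key} with $j=0$ and $u=0$. Their sum is at most $C_X2^{-\bar n}$.
\end{proof}

We can now prove Theorem \ref{main}. By Lemma \ref{static}, $\|\Phi(e^{i\eta\cdot p})\|$ is bounded
uniformly in $\eta$, $\rho$ and $L$. By Fatou's lemma it is therefore enough to treat exponentials
$\varphi,\psi$. The case $\tau=0$ is Proposition \ref{termwise} with $h=0$. For $\tau>0$, write
$\tau=J\theta$ with $J$ an integer and $\theta\le\theta_0$. We claim that for $0\le h\le J$ and every
$\theta$-word $X=S_{n_h}(\theta\rho)\cdots S_{n_1}(\theta\rho)\Phi(\varphi)$,
\begin{equation}\label{induction}
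\big(\Phi(\psi),\alpha_{(J-h)\theta\rho}X\big)\longrightarrow
\big\langle\psi,e^{(J-h)\theta(i\xi\cdot p+\cL)}P_{n_h}\cdots P_{n_1}\varphi\big\rangle_M
\end{equation}
in the sense of \eqref{eqmain}.

For $h=J$ this is Proposition \ref{termwise}. Assume it for $h+1$. By Proposition \ref{onestep}, the
Cauchy--Schwarz inequality and the invariance of the norm, the left side of \eqref{induction}
differs from
\[
\sum_{i\le\bar n}\big(\Phi(\psi),\alpha_{(J-h-1)\theta\rho}S_i(\theta\rho)X\big)
\]
by at most $CC_X2^{-\bar n}$ in the limit. This sum is finite, and the induction hypothesis applies
to each term. Letting $\bar n\to\infty$ and using \eqref{sumP}, we get \eqref{induction} for $h$. The
case $h=0$ is the theorem. \qed

\begin{Rmk}\label{nonlinear}
Lemmas \ref{pointwise}--\ref{count} use nothing about the state beyond the bound \eqref{gbound}.
Stationarity enters when we discard the full dynamics from the remainders. We have no substitute for
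this step when the whole gas is out of equilibrium, and we do not derive the nonlinear
Lenard--Balescu equation.
\end{Rmk}

\section{Return to the classical problem}\label{applications}

\subsection{The Lenard--Balescu diffusion}
For a classical tagged particle the predicted generator is the Fokker--Planck operator
\cite{DSR,DLB}
\[
\Lcl\phi=\frac1M\nabla\cdot(MA\nabla\phi),\qquad
A(p)=\int\frac{\pi\,\hat V(k)^2\;k\otimes k}{|\varepsilon_0(k,k\cdot p)|^2}\,
\delta\big(k\cdot(p-q)\big)M(q)\,\frac{dq\,dk}{(2\pi)^d} .
\]
Here $\varepsilon_0$ is the limit of $\varepsilon$ as $\hbar\to0$. Because $\gamma_0$ does not depend
on $\hbar$, this operator can be reached with $V$ fixed, hence with its screening.

\begin{Thm}\label{classical}
Let $V$ be as in Theorem \ref{main}. The closure of $i\xi\cdot p+\Lcl$, defined on $C_c^\infty$,
generates a contraction semigroup on $L^2(M)$. In the tagged case, for all $\tau\ge0$, $\xi\in\R^d$
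and all test functions $\varphi,\psi$,
\[
\lim_{\hbar\to0}\ \limsup_{\rho\to\infty}\ \limsup_{L\to\infty}\
\Big|\big(\Phi(\psi),\alpha_{\rho\tau}\Phi(\varphi)\big)
-\big\langle\psi,e^{\tau(i\xi\cdot p+\Lcl)}\varphi\big\rangle_M\Big|=0 .
\]
\end{Thm}

\begin{proof}
Integrating in $q$, we have
$\Ltag\phi(p)=\hbar^{-2}\int\nu_\hbar(p,k)\{\phi(p+\hbar k)-\phi(p)\}\,dk$, where
\[
\nu_\hbar(p,k)=\frac{\hat V(k)^2}{(2\pi)^{d-1/2}|k|}\cdot
\frac{\exp\big(-\frac12(p\cdot k/|k|+\hbar|k|)^2\big)}{|\varepsilon(k,k\cdot p+\hbar|k|^2/2)|^2} .
\]
Rescale $t$ by $|k|$ in \eqref{chi}. This shows that the second fraction is a smooth function of
$p\cdot k/|k|$ and $\hbar|k|$, with derivatives bounded uniformly in $k$. Moreover
$\nu_0(p,-k)=\nu_0(p,k)$. For $\phi\in C_c^\infty$, the term of order $\hbar^{-1}$ in the Taylor
expansion of $\Ltag\phi$ therefore vanishes, and $\Ltag\phi$ converges uniformly as $\hbar\to0$. The
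limit is $\Lcl\phi$, by polarization of
\[
-\langle\phi,\Ltag\phi\rangle_M=\frac12\int M\nu_\hbar
\Big|\frac{\phi(p+\hbar k)-\phi(p)}\hbar\Big|^2dp\,dk\longrightarrow
\int M\,\nabla\bar\phi\cdot A\nabla\phi\,dp .
\]

The matrix $A$ is smooth, bounded and positive definite at each point. Let $v\in L^2(M)$ be
orthogonal to $(1-i\xi\cdot p-\Lcl)C_c^\infty$. Then $v$ is smooth by elliptic regularity. Test its
equation against $\zeta^2\bar vM$, where $\zeta$ is a real cutoff function, and take real parts. This
gives $\int\zeta^2|v|^2M\le\int|v|^2\,\nabla\zeta\cdot A\nabla\zeta\,M$. Letting $\zeta\to1$ we get
$v=0$. By the Lumer--Phillips theorem, the closure generates a contraction semigroup. By the
Trotter--Kato theorem, $e^{\tau(i\xi\cdot p+\Ltag)}$ converges strongly to this semigroup. It remains
to apply Theorem \ref{main}.
\end{proof}

\subsection{Comparison with known results}\label{literature}
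For Newtonian particles, Duerinckx \cite{Du} proved sharp cumulant estimates and obtained the
Lenard--Balescu operator as a small correction, at times far below $N$. For a tagged particle in an
equilibrium gas, Duerinckx and Saint-Raymond \cite{DSR} reached times $N^r$ with $r<1/18$. The
kinetic time has been reached in two simplified settings. Duerinckx and Le Bihan \cite{DLB} treat a
truncated hierarchy with an added diffusion, in a dimension that grows with the order of truncation.
They take the infinite volume limit, as we do. Bodineau and Le Bris \cite{BLB} treat a background of
particles that do not interact with each other. In both cases screening is absent and the limit is a
linear Landau equation. Theorem \ref{classical} gives the screened equation from a fully interacting
system, but this system is quantum.

For the quantum mean field gas with Boltzmann statistics, the closest result is that of Le Bihan
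\cite{LB}. He justifies the quantum Lenard--Balescu correction up to times $(\log N)^{1-\delta}$,
and he studies the classical limit of the kinetic equation. His data need not be close to
equilibrium. On that time scale, however, the distribution changes only by $o(1)$. Theorem
\ref{main} and Corollary \ref{thermal} follow the gas through an arbitrary number of mean free times.

In the weak coupling regime the density is fixed and there is no screening. There, Benedetto,
Castella, Esposito and Pulvirenti \cite{BCEP04,BCEP08} proved convergence term by term, and Chen and
Holmer \cite{CH} gave a derivation conditional on regularity bounds. Following the program of
Lukkarinen and Spohn \cite{LS09}, Madsen, Nam, Spohn and Tran \cite{MNST} recently controlled the
remainder for lattice fermions at equilibrium, in dimension $d\ge4$ and for short kinetic times.
Their observable is the two-point function of the field, which is damped by the collision frequency.
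Correlations of densities, such as those in \eqref{eqmain}, involve the whole linearized collision
operator. They are singled out in \cite{LS09} as considerably more difficult.

\section*{Appendix. Summation of the rings}

We prove Proposition \ref{termwise}. The sum \eqref{diagrams} now has a fixed finite number of
terms, and constants may depend on the diagram. There are no frozen edges, and the copy
$\Phi(\psi)^*$ has no edges. We call its root $o'$, and the other root $o$. On every edge we use
$|\hat V(k_a)\Gamma_a|\le C|k_a|w(k_a)$, so that Lemma \ref{graph} applies.

\medskip\noindent{\it Step 1: the surviving diagrams.}
By Lemma \ref{graph}, a diagram tends to $0$ if $\ell'\ge1$ or if $G$ is not a cactus. If $\ell'=0$
and $c=2$, then $o'$ is isolated in $G$ and lies in a block of size $2$, with momenta $\mp\xi/\rho$.
For these momenta \eqref{gbound} and \eqref{glimit} give $\sup_\eta e^{|\eta|^2/4}|g_2|\to0$, so the
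diagram tends to $0$.

We are left with $c=1$ and $s=0$. In the same way we may replace each $g_1(0,\eta_j)$ by
$e^{-|\eta_j|^2/2}$, which is the average of $e^{i\eta_j\cdot p}$ against $M$. An edge that lies on
no cycle has momentum $0$ or $\pm\xi/\rho$. The bound $|\hat V(k)|\le C|k|^2$ then gains a factor
$1/\rho$. So only connected cacti in which every edge lies on a cycle survive. We call their cycles
{\it rings}. A double edge is a ring of length $2$.

\medskip\noindent{\it Step 2: separation of the rings.}
Orient each ring. The momenta are the sum of a circulation $k_\nu$ on each ring $\nu$, and of a flow
of size $\xi/\rho$ along a fixed simple path between $o$ and $o'$. Let $\rho\tau_\nu$ be the time of
the first edge of ring $\nu$, and write $t_a=\rho\tau_\nu+v_a$ for its other edges. The Jacobian
cancels the factor $\rho^{-\ell}$. The circulations cancel at each vertex, so
\[
\eta=\sum_av_a\bk_a+O(1).
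\]
The edges in this sum form a spanning tree. Hence, if all $|k_\nu|\ge\epsilon$, the Gaussian
dominates the integrand in the variables $v$, uniformly for large $\rho$. By \eqref{treeint}, the
region where some $|k_\nu|<\epsilon$ contributes $O(\epsilon^d)$. We may therefore pass to the limit
at fixed $(\tau_\nu,v_a,k_\nu)$.

Almost surely the $\tau_\nu$ are distinct and are not multiples of $\theta$. So the only orders that
survive are those in which the rings are applied one after another, each within one factor of the
word. A ring then meets the root and the earlier rings in at least one particle, by the definition
of a diagram. It meets them in only one, because $G$ is a cactus.

After each complete ring, the operator is a multiple of a Weyl operator whose first argument is
$\xi/\rho$ at one particle and $0$ at the others. We call this particle the {\it carrier}. It is the
last particle of the path from $o$ to $o'$ that has been introduced so far. A ring that does not
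contain the carrier leaves it unchanged. A ring that contains it may pass the role to any of its
particles. In the collective case, the sum over $o'$ is the sum over all these choices. In the tagged
case the carrier is always $o$.

A ring lasts a time $O(1)$, so in the limit it acts as it does for $\xi=0$. Between two rings, the
free evolution lasts a time $\rho\tau+O(1)$. In the limit it multiplies the operator by
$e^{i\tau\xi\cdot p_j}$, where $j$ is the carrier. Thus the limit is computed as follows. Start from
$\varphi(p_o)$ and apply free flights and rings in turn. Integrate the resulting function of the
momenta against $\bar\psi(p_{o'})\prod_jM(p_j)$, and integrate over the ordered times $\tau_\nu$.

\medskip\noindent{\it Step 3: one ring.}
Number the particles of a ring $0,\dots,r-1$, where $0$ is the old one. Let the edge
$a\in\{1,\dots,r\}$ carry $e^{ik\cdot(x_a-x_{a-1})}$ at time $t_a$, with $x_r=x_0$. Apply the $r$
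commutators to $\varphi(p_0)$, in decreasing order of the times. The result is a function of the
momenta and of the differences of the times. Integrate it against Schwartz functions
$f_0\otimes\dots\otimes f_{r-1}$, over $t_1,\dots,t_{r-1}\in\R$ with $t_r=0$, and against
$\frac12\hat V(k)^rdk/(2\pi)^d$. We denote the outcome by $\int\varphi\,Q_r(f_0,\dots,f_{r-1})$.

This is the sum of all the rings of length $r$ attached to particle $0$. Indeed the factor $\frac12$
accounts for the two orientations, and the orders of the edges that are not allowed in a diagram
give a vanishing commutator.

Put $\check f(\eta)=\int e^{i\eta\cdot p}f(p)dp$. For $\varphi=e^{i\eta\cdot p}$ the integrand is
\[
\prod_a\Gamma_a\cdot\check f_0(\eta-t_1k)\prod_{j=1}^{r-1}\check f_j\big((t_j-t_{j+1})k\big).
\]
The time integrals give a factor $|k|^{1-r}$, which is compensated by $\hat V(k)^r$. The derivatives
of $\Gamma_a$ in $\eta$ are bounded by powers of $|k|$. So $Q_r$ is a multilinear map on Schwartz
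functions.

We compute it for $f_1=\dots=f_{r-1}=f$ real, with the rules of Keldysh and Langreth \cite{Ke,La}.
Write each commutator as a right multiplication ($\sigma_a=+$) plus a left multiplication
($\sigma_a=-$), with coefficient $-i\sigma_a/\hbar$. In both cases the later times stand closer to
$\varphi$. Let $\mathsf e(t)=W(k,tk)$. A particle $j\ge1$ receives $\mathsf e(t_j)$ and
$\mathsf e(t_{j+1})^*$. It contributes $\Pi_{\sigma_j\sigma_{j+1}}(t_j-t_{j+1})$, where the averages
of $\mathsf e(t)\mathsf e(0)^*$ and of $\mathsf e(0)^*\mathsf e(t)$ are
\[
\Pi^>(t)=e^{-i\hbar t|k|^2/2}\check f(tk),\qquad\Pi^<(t)=e^{i\hbar t|k|^2/2}\check f(tk),
\]
and the matrix $\Pi$ has the form
\begin{equation}\label{form}
F_{-+}=F^>,\qquad F_{+-}=F^<,\qquad F_{++}=F^<+F^R,\qquad F_{--}=F^>-F^R .
\end{equation}
Here $F^R=\mathbf 1_{t>0}(F^>-F^<)$, and we also set $F^A=-\mathbf 1_{t<0}(F^>-F^<)$.

Summing over the sign and the time of an inner edge gives the product
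\[
(F\star F')_{\sigma\sigma'}=F_{\sigma+}*F'_{+\sigma'}-F_{\sigma-}*F'_{-\sigma'} .
\]
Since $F^>-F^<=F^R-F^A$, this product is again of the form \eqref{form}, with
\[
(F\star F')^{\gtrless}=F^R*F'^{\gtrless}+F^{\gtrless}*F'^A,\qquad
(F\star F')^{R,A}=F^{R,A}*F'^{R,A}.
\]
Let $\tilde F(\omega)=\int e^{-it\omega}F(t)dt$, and let $\chi_f$ be given by \eqref{chi} with
$\check f(tk)$ in place of the Gaussian. Then $\frac i\hbar\hat V\tilde\Pi^R=\chi_f$ and
$\frac i\hbar\hat V\tilde\Pi^A=\bar\chi_f$. Hence the chain
$D=(-i\hat V/\hbar)^r\,\Pi\star\dots\star\Pi$, with $r-1$ factors, satisfies
\begin{equation}\label{chain}
\tilde D^{\gtrless}=-\hbar^{-2}\,\hat V(k)^2\,e_r(\chi_f)\,\tilde\Pi^{\gtrless},
\end{equation}
where $e_r$ is defined in \eqref{er}.

Particle $0$ receives $\mathsf e(t)^*$ with the sign $\sigma_1$ and $\mathsf e(0)$ with the sign
$\sigma_r$, where $t=t_1$. Put $\omega_\pm=k\cdot p\pm\hbar|k|^2/2$. Then
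\[
\mathsf e(t)^*\varphi(p)\,\mathsf e(0)=e^{-it\omega_+}\varphi(p+\hbar k),\qquad
\mathsf e(0)\,\varphi(p)\,\mathsf e(t)^*=e^{-it\omega_-}\varphi(p-\hbar k).
\]
When $\sigma_1=\sigma_r$ the same phases occur, with $\varphi(p)$ unshifted. Summing against
$\sigma_1\sigma_rD_{\sigma_1\sigma_r}(t)$ and integrating in $t$, we get
\[
\tilde D^>(\omega_+)\{\varphi(p)-\varphi(p+\hbar k)\}+\tilde D^<(\omega_-)\{\varphi(p)-\varphi(p-\hbar k)\}.
\]
The two terms are exchanged by $k\mapsto-k$, because
$\chi_f(-k,-\omega)=\overline{\chi_f(k,\omega)}$. Moreover
$\tilde\Pi^>(\omega_+)=2\pi\int f(q)\,\delta(k\cdot(p-q+\hbar k))\,dq$. Let $\cB_{r,f}$ be the kernel
\eqref{kernel} with $e_r(\chi_f)$ in place of $|\varepsilon|^{-2}$. By \eqref{chain},
\[
\int\varphi\,Q_r(f_0,f,\dots,f)=\int\cB_{r,f}\,f_0(p)f(q)\{\varphi(p')-\varphi(p)\}\,dp\,dq\,dk .
\]
The kernel is invariant under $(p,q,k)\mapsto(p',q',-k)$. Therefore
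\begin{equation}\label{Qr}
Q_r(f_0,f,\dots,f)(p)=\int\cB_{r,f}\,\{f_0(p')f(q')-f_0(p)f(q)\}\,dq\,dk .
\end{equation}

\medskip\noindent{\it Step 4: conclusion.}
By conservation of energy, the braces in \eqref{Qr} vanish for $f_0=f=M$. So $Q_r(M,\dots,M)=0$, and
the variation of $\cB_{r,f}$ does not contribute to the derivative at $M$. For $M\phi$ in the
Schwartz class this gives, first for real $\phi$ and then by linearity,
\begin{equation}\label{lin}
Q_r(M\phi,M,\dots,M)=M\Ltag_r\phi,\qquad
\sum_{j=0}^{r-1}Q_r(M,\dots,\underset{j}{M\phi},\dots,M)=M\Lcol_r\phi .
\end{equation}

We now evaluate the expression found in Step 2, starting from the ring applied last. At the outset
the carrier is integrated against $M\phi$ with $\phi=\bar\psi$, and every other particle against $M$.
A free flight replaces $\phi$ by $e^{i\tau\xi\cdot p}\phi$. A ring that does not contain the carrier
gives $Q_r(M,\dots,M)=0$. By \eqref{lin}, a ring of length $r$ that contains it, summed over the
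allowed choices of the next carrier, replaces $\phi$ by $\cL_r\phi$. In each case the expression
keeps its form.

The integral over the ordered times $\tau_\nu$ within a factor $S_n(\theta\rho)$, summed over the
lengths of its rings, is the Dyson formula for $P_n$. So the limit is
$\int M\varphi\,P_{n_1}\cdots P_{n_h}\bar\psi$. The operators $i\xi\cdot p$ and $\cL_r$ are symmetric
for the bilinear form $\int M\phi_1\phi_2$, and hence so are the $P_n$. The limit therefore equals
$\langle\psi,P_{n_h}\cdots P_{n_1}\varphi\rangle_M$. \qed

\end{document}
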